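# The Bethe–Sommerfeld conjecture for integrable and measure potentials in two and three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a periodic Schrödinger operator $-\Delta+V$ in dimension two or three has finitely many spectral gaps, with no regularity assumption on $V$. The potential may be any locally integrable function, or any measure not charging sets of zero capacity, whose negative part has relative form bound less than one. In particular, $\delta$-interactions on periodic surfaces are covered. The conclusion fails for nonnegative potentials in weak $L^1$. If the mass of $|V|$ per cell is small, there are no gaps at all. In every dimension $d\ge3$ we also obtain two-term asymptotics of the integrated density of states.

## 1. Introduction

We study the band spectrum of the operator $H=-\Delta+V$ in $L^2(\mathbb R^d)$, $d\geq2$, where $V=V_+-V_-$ is a real Radon measure, periodic with respect to a lattice $\Gamma$. We call $V$ *admissible* if $V_+$ vanishes on Borel sets of zero $H^1$-capacity and there are $a\in[0,1)$ and $b\ge0$ such that

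$$
\int|u|^2\,dV_-\le a\int|\nabla u|^2\,dx+b\int|u|^2\,dx,\qquad u\in C_c^\infty(\mathbb R^d).\tag{1.1}
$$

The condition on $V_+$ is automatic when $V\in L^1_{\rm loc}$. The operator $H$ is defined by the form $\int|\nabla u|^2dx+\int|u|^2dV$. Its spectrum is the union of the *bands*, the ranges of the Floquet eigenvalues $E_1(k)\le E_2(k)\le\cdots$; see Section 2.

The conjecture of Bethe and Sommerfeld [21] asserts that only finitely many gaps separate these bands. For regular potentials it was proved by Popov and Skriganov [15] and by Dahlberg and Trubowitz [2] for $d=2$, by Skriganov [19] for $d=3$, and by Helffer and Mohamed [8] for $d=4$. Parnovski [12] proved it for smooth potentials in all dimensions; see also Veliev [22].

In low dimensions there are quantitative versions. Let $\mathfrak m(\lambda)$ be the number of bands containing $\lambda$, and let $\zeta(\lambda)$ be the largest $t$ such that $[\lambda-t,\lambda+t]$ lies in a single band. For regular potentials, $d\le4$ and large $\lambda$, one has

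$$
\mathfrak m(\lambda)\ge c\lambda^{\frac{d-1}4},\qquad \zeta(\lambda)\ge c\lambda^{\frac{3-d}4};\tag{1.2}
$$

see [2, 19, 13, 14].

Less is known for singular potentials. Karpeshina [10] proved the conjecture in dimensions two and three for a class of non-smooth functions, which in dimension three admits Coulomb and some stronger singularities. To our knowledge, the three-dimensional problem has remained open for general $V\in L^1_{\rm loc}$, even when $V\geq 0$. The same is true of $\delta$-interactions on general periodic surfaces, the multidimensional analogues of the Kronig–Penney model (see [1, 3] for such operators). The answer for singular models is not evident: periodic quantum graphs, for instance, often have infinitely many gaps [4].

Our main result establishes the conjecture, together with (1.2), for all admissible potentials in dimensions two and three.

**Theorem 1.1.** *Let $d\in\{2,3\}$. There is $c>0$, depending only on $\Gamma$, with the following property. For every admissible $V$ and all sufficiently large $\lambda$, the interval*

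$$
\big[\lambda-c\lambda^{\frac{3-d}4},\ \lambda+c\lambda^{\frac{3-d}4}\big]
$$

*is contained in at least $c\lambda^{(d-1)/4}$ bands of $H$. In particular, $\sigma(H)$ contains a half-line and has finitely many gaps.*

*Remark 1.1.* The following periodic potentials are admissible:

- every nonnegative $V\in L^1_{\rm loc}$;
- every signed measure with $|V|(B(x,r))\le Cr^\sigma$ for all $x$, all $r\le1$ and some $\sigma>d-2$, which includes fractal measures and $\delta$-interactions of any strength and sign on Lipschitz hypersurfaces;
- for $d=3$, every $V\in L^1_{\rm loc}$ whose negative part belongs to $L^{3/2}_{\rm loc}$ or to the Kato class, or is bounded apart from isolated singularities $\beta|x-x_0|^{-2}$ with $\beta<1/4$.

Local integrability cannot be relaxed to weak $L^1$, and hence not to any $L^p$ with $p<1$.

**Proposition 1.1.** *The potential $V(x)=\sum_{j=1}^d|\sin\pi x_j|^{-1}$ is nonnegative and locally in weak $L^1$. The operator $-\Delta+V$, with form domain $H^1\cap L^2(V\,dx)$, has infinitely many spectral gaps.*

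Let $\Omega$ be a cell of $\Gamma$, and put $\overline V=V(\Omega)/|\Omega|$ and $M=|V|(\Omega)/|\Omega|$. The next theorem says that no gap opens when $M$ is small.

**Theorem 1.2.** *Let $d\in\{2,3\}$. There is $\varepsilon_0=\varepsilon_0(\Gamma,a,b)>0$ such that $\sigma(H)=[\inf\sigma(H),\infty)$ for every admissible $V$ with $M\le\varepsilon_0$.*

Both theorems rest on an estimate for the counting function $N(\lambda,k)=\#\{j:E_j(k)<\lambda\}$. We write $N_0(\lambda,k)$ for this function when $V=0$, and $\langle\cdot\rangle$ for the average over the quasi-momentum $k$.

**Theorem 1.3.** *Let $d\ge2$ and let $V\ne0$ be admissible. There is $C=C(\Gamma,a)$ such that, for $\lambda\ge2\max\{b,M\}$,*

$$
\big\langle|N(\lambda,\cdot)-N_0(\lambda,\cdot)|\big\rangle\le
\begin{cases}CM\log(\lambda/M),&d=2,\\ CM\lambda^{d/2-1},&d\ge3.\end{cases}\tag{1.3}
$$

*If $d\ge3$, then moreover*

$$
\big\langle|N(\lambda,\cdot)-N_0(\lambda-\overline V,\cdot)|\big\rangle=o(\lambda^{d/2-1}),\qquad\lambda\to\infty.\tag{1.4}
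$$

The integrated density of states $\mathcal N(\lambda)=|\Omega|^{-1}\langle N(\lambda,\cdot)\rangle$ is constant on each gap. Hence (1.4) has the following immediate consequence, in which $\mathcal V_d$ is the volume of the unit ball.

**Corollary 1.1.** *If $d\ge3$ and $V$ is admissible, then*

$$
\mathcal N(\lambda)=\frac{\mathcal V_d}{(2\pi)^d}\Big(\lambda^{d/2}-\frac d2\,\overline V\lambda^{d/2-1}\Big)+o(\lambda^{d/2-1}).
$$

*In particular, if there are infinitely many gaps, their lengths tend to zero.*

*Remark 1.2.* Dimension three is critical for the argument. A potential of unit mass moves about $\lambda^{d/2-1}$ eigenvalues across $\lambda$. The oscillation of $N_0(\lambda,\cdot)$ that produces the overlap has size $\lambda^{(d-1)/4}$. The two orders agree when $d=3$, so we need the little $o$ in (1.4), whereas a direct trace norm estimate gives only $O(\lambda^{d/2-1}\log\lambda)$. For $d\geq4$ we do not prove that the number of gaps is finite.

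The passage from averaged counting estimates to band overlap follows [2, 13]. To prove Theorem 1.3 we apply the Birman–Schwinger principle outside a thin shell around the Fermi sphere. We remove the logarithm by estimating the Birman–Schwinger operator in the weak trace class, using Matsaev's theorem on triangular truncation [7, Ch. III]. For earlier Schatten class estimates of such operators at positive energies, see Pushnitski [16] and Frank and Sabin [5].

Section 2 contains the operator estimates. Theorem 1.3 is proved in Section 3, and the results on gaps in Section 4.

### Notations

- $\Gamma^*=\{m:m\cdot\gamma\in2\pi\mathbb Z\text{ for all }\gamma\in\Gamma\}$. The cells $\Omega$ and $\Omega^*$ of $\Gamma$ and $\Gamma^*$ are half-open parallelepipeds, so $|\Omega||\Omega^*|=(2\pi)^d$. We put $\langle f\rangle=|\Omega^*|^{-1}\int_{\Omega^*}f(k)\,dk$.
- For a periodic measure $W$ we put $\overline W=W(\Omega)/|\Omega|$ and $W[u]=\int_\Omega|u|^2dW$. We write $\mu=|V|$, so that $\overline\mu=M$.
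- $\|\nu\|$ is the total mass of a finite nonnegative measure $\nu$.
- $n(s;T)$ is the number of singular values of $T$ greater than $s$, and $\|T\|_p$ is the Schatten norm. We use freely the inequalities $n(s;T)\le s^{-p}\|T\|_p^p$ and $n(s_1+s_2;T_1+T_2)\le n(s_1;T_1)+n(s_2;T_2)$.
- $\operatorname{ind}(q;X)$ is the maximal dimension of a subspace of $X$ on which the form $q$ is negative definite.

## 2. Preliminaries

We first recall the definition of $H$ and of its fibres. By (1.1), $V_-$ also vanishes on sets of zero capacity. Thus the quasi-continuous representative of $u\in H^1_{\rm loc}$, which we always use, is defined $\mu$-almost everywhere, and (1.1) extends to $H^1$. The form of $H$ is closed and bounded below on $H^1\cap L^2(V_+)$; see [6, Ch. 2 and 6].

Let $H^1_k$ be the space of $u\in H^1_{\rm loc}$ such that $u(x+\gamma)=e^{ik\cdot\gamma}u(x)$ for $\gamma\in\Gamma$. For such functions $\|\cdot\|$ denotes the norm of $L^2(\Omega)$. Apply (1.1) to $\chi(x/L)u(x)$ with $\chi\in C_c^\infty$, divide by $L^d$ and let $L\to\infty$. This gives

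$$
V_-[u]\le a\|\nabla u\|^2+b\|u\|^2,\qquad u\in H^1_k.\tag{2.1}
$$

Parseval's identity for the Floquet transform $u\mapsto\sum_\gamma e^{-ik\cdot\gamma}u(\cdot+\gamma)$ holds with respect to every nonnegative periodic measure. Therefore, as in [18, Sec. XIII.16], $H$ is the direct integral of the operators defined by

$$
\|\nabla u\|^2+V[u],\qquad u\in H_k^1,\quad V_+[u]<\infty.
$$

These operators have compact resolvent by (2.1). After the factor $e^{ik\cdot x}$ is removed, their forms have a common domain and depend polynomially on $k$. Their eigenvalues $E_j(k)$ are therefore continuous, and $\sigma(H)$ is the union of the bands.

For $V=0$ the normalized eigenfunctions are $e_\xi=|\Omega|^{-1/2}e^{i\xi\cdot x}$ with $\xi\in k+\Gamma^*$. Hence

$$
v(\lambda):=\langle N_0(\lambda,\cdot)\rangle=|\Omega^*|^{-1}\mathcal V_d\,\lambda^{d/2},\qquad\lambda>0.\tag{2.2}
$$

We need the Birman–Schwinger principle only in finite dimension.

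**Lemma 2.1.** *Let $T$ be an invertible self-adjoint operator on a finite-dimensional Hilbert space $X$, let $J$ be a linear map from $X$ to a Hilbert space, and let $A>0$. Then*

$$
|\operatorname{ind}(T\pm AJ^*J;X)-\operatorname{ind}(T;X)|\le n\big(\tfrac1{2A};JT^{-1}J^*\big).
$$

*Proof.* As $\beta$ moves from $0$ to $\pm A$, the operator $T+\beta J^*J$ is singular for finitely many values of $\beta$. Its index changes only at these values, and by at most the dimension of the kernel. The map $J$ sends this kernel injectively into the eigenspace of $JT^{-1}J^*$ for the eigenvalue $-1/\beta$, whose modulus is at least $1/A$. ∎

We also use the classical fact that, for $d\ge3$, the Newtonian potential of a finite measure is finite outside a set of zero capacity [11, Ch. III].

**Lemma 2.2.** *Let $d\geq 3$ and let $W\ge0$ be a periodic Radon measure vanishing on sets of zero capacity. For every $\varepsilon>0$ there is a periodic Borel set $F$ such that $\overline{1_{F^c}W}\le\varepsilon$ and, for every $\eta>0$,*

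$$
(1_FW)[u]\le\eta\|\nabla u\|^2+C_\eta\|u\|^2,\qquad u\in H^1_k,\tag{2.3}
$$

*with $C_\eta$ independent of $k$.*

*Proof.* The periodic function $U_r(x)=\int_{|x-y|<r}|x-y|^{2-d}dW(y)$ is finite $W$-almost everywhere. It therefore decreases to zero $W$-almost everywhere as $r\to0$. Egorov's theorem gives a periodic set $F$ with $\overline{1_{F^c}W}\le\varepsilon$ on which the convergence is uniform.

The kernel $\mathcal G_E$ of $(-\Delta+E)^{-1}$ satisfies $0<\mathcal G_E(x)\le C|x|^{2-d}e^{-|x|\sqrt{E/2}}$. Consequently

$$
\eta_E:=\sup_{x\in F}\int\mathcal G_E(x-y)\,dW(y)\longrightarrow0\qquad\text{as }E\to\infty.
$$

For $u\in C_c^\infty$, Schur's test gives $\|(-\Delta+E)^{-1/2}(u1_FW)\|_{L^2}^2\le\eta_E\int_F|u|^2dW$. Pairing $u1_FW$ with $u$, we obtain

$$
\int_F|u|^2dW\le\eta_E\int(|\nabla u|^2+E|u|^2)\,dx.
$$

This passes to $H^1_k$ in the same way as (2.1). ∎

The next lemma is a special case of Matsaev's theorem. We include a proof, which is the operator version of Kolmogorov's argument for conjugate functions; compare [17].

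**Lemma 2.3.** *Let $\nu,\omega$ be finite nonnegative measures on $\mathbb R^d$, with $\nu$ of bounded support, and put $p(x)=\int e^{ix\cdot\xi}d\omega(\xi)$. The operator $S$ on $L^2(\nu)$ with kernel $\operatorname{sgn}(x_1-y_1)\,p(x-y)$ satisfies*

$$
n(s;S)\le10\,s^{-1}\|\nu\|\|\omega\|,\qquad s>0.
$$

*Proof.* Suppose first that $\nu$ has finite support. The operator $P$ with kernel $p(x-y)$ is nonnegative and has trace $\|\nu\|\|\omega\|$, while $S^*=-S$. Order the points of the support by their first coordinate. Then $Z=P+S$ is block triangular and has the same diagonal blocks as $P$. Its eigenvalues $z_j$ are therefore nonnegative, with sum $\operatorname{tr}P$.

Put $Y=Z(s+Z)^{-1}$. For $w=(s+Z)f$ we have $Yw=Zf$ and

$$
\operatorname{Re}(Yw,w)=s(Pf,f)+\|Zf\|^2\ge\|Yw\|^2.
$$

It follows that

$$
\|Y\|_2^2\le\operatorname{Re}\operatorname{tr}Y=\sum_j\frac{z_j}{s+z_j}\le\frac{\operatorname{tr}P}s.
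$$

If $\|Zf\|>s\|f\|$, then $\|Yw\|>\frac12\|w\|$. Thus $n(s;Z)\le n(\frac12;Y)\le4s^{-1}\operatorname{tr}P$, and so $n(2s;S)\le n(s;Z)+n(s;P)\le5s^{-1}\operatorname{tr}P$.

For general $\nu$, replace $x$ and $y$ in the kernel by $2^{-j}\lfloor2^jx\rfloor$ and $2^{-j}\lfloor2^jy\rfloor$. The resulting operators obey the bound, by the first case applied to the image of $\nu$. Their kernels converge boundedly to that of $S$ at every point, including the points with $x_1=y_1$. The operators thus converge in Hilbert–Schmidt norm, and the bound passes to the limit. ∎

We now introduce a truncated resolvent. Fix $R\ge2$; in the rest of this section constants may depend on $R$, $d$ and $\Gamma$. For $\rho>0$ and $0<\delta\le\rho/2$ put

$$
\Sigma=\{\xi:\ ||\xi|-\rho|\le\delta\},\qquad
g(\xi)=\frac{1_{\{|\xi|<R\rho\}\setminus\Sigma}(\xi)}{|\xi|^2-\rho^2},\qquad
G(x)=\frac1{(2\pi)^d}\int e^{ix\cdot\xi}g(\xi)\,d\xi.
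$$

For a finite measure $\nu\geq0$ of bounded support, $G_\nu$ denotes the operator on $L^2(\nu)$ with kernel $G(x-y)$. Displaying the parameters, we have $G_{\rho,\delta}(x)=\rho^{d-2}G_{1,\delta/\rho}(\rho x)$. It therefore suffices to prove the next two lemmas for $\rho=1$.

**Lemma 2.4.** *One has $n(s;G_\nu)\le Cs^{-1}\rho^{d-2}\|\nu\|$, with $C$ independent of $s$, $\nu$, $\rho$ and $\delta$.*

*Proof.* If $f\in L^1$, the operator with kernel $\int e^{i(x-y)\cdot\xi}f(\xi)\,d\xi$ is an integral of rank-one operators, and its trace norm is at most $\|\nu\|\|f\|_{L^1}$. We may therefore discard multipliers whose $L^1$ norm is bounded uniformly in $\delta$. By a partition of unity and a rotation, it remains to treat $\chi g$, where $\chi\geq0$ is smooth and supported in the ball of radius $1/4$ about $(1,0,\dots,0)$.

As in the usual proof of the limiting absorption principle [9, Ch. XIV], we write this part of the sphere as a graph. With $\xi=(\xi_1,\xi')$, put

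$$
\phi=\sqrt{1-|\xi'|^2},\qquad t=\xi_1-\phi,\qquad h(t,\xi')=\frac{\chi(\phi+t,\xi')}{t+2\phi}.
$$

On the support of $\chi$ we have $|\xi|^2-1=t(t+2\phi)$ and $|t|/2\le||\xi|-1|\le|t|$. Hence $\chi g=h/t$ for $|t|>2\delta$, and $\chi g=0$ for $|t|\le\delta$. Let

$$
\psi(t)=\frac t{t^2+\delta^2}-\frac t{t^2+1}.
$$

The difference $\chi g-h(0,\xi')\psi(t)$ is supported in $|\xi'|\le1/4$. It is bounded by $C/\delta$ for $|t|\le2\delta$, by $C(1+\delta^2|t|^{-3})$ for $2\delta<|t|\le1$, and by $C|t|^{-3}$ for $|t|>1$. It can thus be discarded.

For the remaining multiplier,

$$
\int e^{ix\cdot\xi}h(0,\xi')\psi(t)\,d\xi
=i\pi\operatorname{sgn}(x_1)\big(e^{-\delta|x_1|}-e^{-|x_1|}\big)\int e^{i(x_1\phi+x'\cdot\xi')}h(0,\xi')\,d\xi'.
$$

Here $h\ge0$, and $e^{-\eta|x_1|}$ is the Fourier transform of a probability measure for every $\eta>0$. Lemma 2.3 therefore applies to each of the two terms, with $\|\omega\|=\int h(0,\xi')\,d\xi'$. ∎

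**Lemma 2.5.** *If $d\ge3$, then*

$$
|G(x)|\le C\rho^{d-2}(1+\rho|x|)^{-\frac{d-1}2}(1+\delta|x|)^{-1}.
$$

*Proof.* Put $r=|x|$ and $B=(1+r)^{-(d-1)/2}$. The Fourier transform of surface measure on the unit sphere has the form $\sum_\pm e^{\pm ir}\Phi_\pm(r)$, where $|\Phi_\pm^{(j)}(r)|\le C(1+r)^{-(d-1)/2-j}$ for $j=0,1$ [20, Sec. 1.2]. Thus

$$
G(x)=\frac1{(2\pi)^d}\sum_\pm\int_Ie^{\pm itr}\frac{p_\pm(t)}{t-1}\,dt,\qquad p_\pm(t)=\frac{t^{d-1}\Phi_\pm(tr)}{t+1},
$$

where $I=(0,1-\delta)\cup(1+\delta,R)$. Since $1+tr\ge t(1+r)/R$ and $d\ge3$, we have $|p_\pm|+|p_\pm'|\le CB$ on $(0,R)$.

Replacing $p_\pm(t)$ by $p_\pm(1)$ therefore costs at most $CB$. Moreover,

$$
\Big|\int_I\frac{e^{\pm itr}}{t-1}\,dt\Big|\le2\Big|\int_\delta^1\frac{\sin tr}t\,dt\Big|+\log R\le C.
$$

Hence $|G(x)|\le CB$. On the other hand, $1_I(t)p_\pm(t)/(t-1)$ has total variation at most $CB/\delta$, so an integration by parts gives $|G(x)|\le CB/(\delta r)$. ∎

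For a fixed measure, the two lemmas combine to give a little $o$.

**Lemma 2.6.** *Let $d\ge3$, and suppose that $\nu$ vanishes on sets of zero capacity. For each $s>0$ we have $n(s;G_\nu)=o(\rho^{d-2})$ as $\rho\to\infty$, uniformly in $\delta$.*

*Proof.* Let $D=\{x:\int|x-y|^{2-d}d\nu(y)>L\}$. Then $\nu(D)\to0$ as $L\to\infty$. By Lemma 2.5,

$$
\rho^{2-d}\|G_\nu-1_DG_\nu1_D\|_2^2\le C\int_{D^c}\int\frac{|x-y|^{2-d}}{1+\rho|x-y|}\,d\nu(y)\,d\nu(x).
$$

The right side tends to zero as $\rho\to\infty$, by dominated convergence. Applying Lemma 2.4 to $1_D\nu$, we get

$$
\limsup_{\rho\to\infty}\ \sup_\delta\ \rho^{2-d}n(s;G_\nu)\le Cs^{-1}\nu(D).
$$

Now let $L\to\infty$. ∎

We return to the periodic problem. From now on

$$
\lambda=\rho^2,\qquad\delta=\Lambda/\rho,\qquad0<\Lambda\le\lambda/2.
$$

Decompose $H^1_k=X_0\oplus X_1\oplus X_2$, and accordingly $u=u_0+u_1+u_2$, by sorting the frequencies $\xi\in k+\Gamma^*$:

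$$
X_0:\ \xi\in\Sigma,\qquad X_1:\ \xi\notin\Sigma,\ |\xi|<R\rho,\qquad X_2:\ |\xi|\ge R\rho.
$$

The first two spaces are finite-dimensional and carry the inner product of $L^2(\Omega)$. We have

$$
\langle\dim X_0\rangle=|\Sigma|/|\Omega^*|\le C\Lambda\rho^{d-2}.\tag{2.4}
$$

Let $T$ be the restriction of $-\Delta-\lambda$ to $X_1$, and let $J:X_1\to L^2(\Omega,\mu)$ be the natural map. Our Birman–Schwinger operator is $K(k)=JT^{-1}J^*$. Its kernel is

$$
K(k;x,y)=\frac1{|\Omega|}\sum_{\xi\in k+\Gamma^*}g(\xi)e^{i\xi\cdot(x-y)}.
$$

**Lemma 2.7.** *For $s>0$,*

$$
\langle n(s;K)\rangle\le
\begin{cases}CMs^{-1}\log(\lambda/\Lambda),&d=2,\\[2pt] C\rho^{d-2}\big(Ms^{-1}+M^2s^{-2}\Lambda^{-1}\big),&d\ge3.\end{cases}\tag{2.5}
$$

*If $d\ge3$ and $V$, $s$, $\Lambda$ are fixed, then*

$$
\limsup_{\rho\to\infty}\rho^{2-d}\langle n(s;K)\rangle\le CM^2s^{-2}\Lambda^{-1}.\tag{2.6}
$$

*Proof.* Since $\|Je_\xi\|_{L^2(\Omega,\mu)}^2=M$, we have $\langle\|K\|_1\rangle\le M\|g\|_{L^1}/|\Omega^*|$. For $d=2$ one has $\|g\|_{L^1}\le C\log(\rho/\delta)$, which proves (2.5) in that case.

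Let $d\ge3$. For fixed $x,y$, the kernel is a bounded $\Gamma^*$-periodic function of $k$, and $\langle e^{ik\cdot\gamma}K(k;x,y)\rangle=G(x-y+\gamma)$ for $\gamma\in\Gamma$. Hence

$$
K(k;x,y)=\sum_{\gamma\in\Gamma}e^{-ik\cdot\gamma}G(x-y+\gamma)\qquad\text{in }L^2(\Omega^*).
$$

Write $K=K'+K''$, where $K'$ is the sum over the finite set $\Gamma_0=\{\gamma\in\Gamma:|\gamma|\le2\operatorname{diam}\Omega\}$.

Let $\nu$ be the restriction of $\mu$ to $\Omega+\Gamma_0$. Up to a translation and a unimodular factor, the term of $K'$ with index $\gamma$ is $1_{\Omega+\gamma}G_\nu1_\Omega$. By Lemma 2.4, $n(s/2;K')\le CMs^{-1}\rho^{d-2}$. By Lemma 2.6, $n(s/2;K')=o(\rho^{d-2})$. Both estimates are uniform in $k$.

For $\gamma\notin\Gamma_0$ and $x,y\in\Omega$ we have $|x-y+\gamma|\ge|\gamma|/2$. Parseval's identity and Lemma 2.5 then give

$$
\langle\|K''\|_2^2\rangle\le CM^2\rho^{d-3}\sum_{\gamma\notin\Gamma_0}\frac{|\gamma|^{1-d}}{(1+\delta|\gamma|)^2}\le\frac{CM^2\rho^{d-3}}\delta=\frac{CM^2\rho^{d-2}}\Lambda.
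$$

Both assertions follow. ∎

The last lemma of this section says that on $X_0$ a periodic measure acts essentially as its mean.

**Lemma 2.8.** *Let $d\ge3$, and let $W$ be a real periodic Radon measure such that $|W|$ vanishes on sets of zero capacity. Let $B_W(k)$ be the operator on $X_0$ with form $W[u]-\overline W\|u\|^2$. For fixed $s,\Lambda>0$ we have $\langle n(s;B_W)\rangle=o(\rho^{d-2})$.*

*Proof.* Apply Lemma 2.2 to $|W|$, and put $W'=1_FW$ and $W''=1_{F^c}W$. The forms $W''_\pm$ on $X_0$ are nonnegative, with traces $\overline{W''_\pm}\dim X_0$. By (2.4),

$$
\langle\|B_{W''}\|_1\rangle\le C\varepsilon\Lambda\rho^{d-2}.
$$

Let $w_m=|\Omega|^{-1}\int_\Omega e^{-im\cdot x}dW'$ for $m\in\Gamma^*$. By the Cauchy–Schwarz inequality and (2.3), $W'$ is a bounded functional on periodic $H^1$ functions. Hence $\sum_{m\ne0}|w_m|^2|m|^{-2}<\infty$. In the basis $(e_\xi)$, the matrix of $B_{W'}$ has zero diagonal and off-diagonal entries $w_{\xi-\tilde\xi}$. Therefore

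$$
\langle\|B_{W'}\|_2^2\rangle=\frac1{|\Omega^*|}\sum_{0<|m|\le3\rho}|w_m|^2\,|\Sigma\cap(\Sigma-m)|.
$$

On $\Sigma$ the function $|\xi|^2$ ranges over an interval of length $4\Lambda$. Thus $\Sigma\cap(\Sigma-m)$ lies in the slab $|2\xi\cdot m+|m|^2|\le4\Lambda$, which has width $4\Lambda/|m|$. A hyperplane section of $\Sigma$ is an annulus or a ball, with radii $0\le r_1\le r_2\le2\rho$ satisfying $r_2^2-r_1^2\le4\Lambda$. Since $d\ge3$, its measure is at most $C\Lambda\rho^{d-3}$. Consequently

$$
\rho^{2-d}\langle\|B_{W'}\|_2^2\rangle\le C\Lambda^2\sum_{0<|m|\le3\rho}\frac{|w_m|^2}{|m|^2}\,\frac{|m|}\rho,
$$

and this tends to zero by dominated convergence. We conclude that $\limsup\rho^{2-d}\langle n(s;B_W)\rangle\le C\varepsilon\Lambda/s$, where $\varepsilon>0$ is arbitrary. ∎

## 3. Proofs of the counting estimates

This section proves Theorem 1.3. Put

$$
\theta=1-a,\qquad R=2/\theta,\qquad A_0=4/\theta,\qquad q[u]=\|\nabla u\|^2-\lambda\|u\|^2.
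$$

Then $N(\lambda,k)$ is the index of $q+V$ on the form domain, and $q[u]=q[u_0]+q[u_1]+q[u_2]$. We shall use the pointwise inequalities

$$
|u|^2\le(1+\theta)|u_2|^2+\tfrac12A_0|u_0+u_1|^2\le(1+\theta)|u_2|^2+A_0\big(|u_0|^2+|u_1|^2\big).\tag{3.1}
$$

We have $(1+\theta)a=1-\theta^2$ and $\theta^2\|\nabla u_2\|^2\ge4\lambda\|u_2\|^2$. Hence (2.1) gives

$$
q[u_2]-(1+\theta)V_-[u_2]\ge\tfrac12\theta^2\|\nabla u_2\|^2+(\lambda-2b)\|u_2\|^2.\tag{3.2}
$$

Both parts of the theorem use the following reduction to the space $X_0$.

**Lemma 3.1.** *Suppose that $A>0$ and real periodic Radon measures $W^+,W^-$ satisfy*

$$
V[u_0+u_1]\le W^+[u_0]+A\mu[u_1],\tag{3.3}
$$

$$
(q+V)[u]\ge(q+W^-)[u_0]+(q-A\mu)[u_1]\tag{3.4}
$$

*for all $u$ in the form domain. Then, with $r(k)=n(\frac1{2A};K(k))$,*

$$
\operatorname{ind}(q+W^+;X_0)-r(k)\le N(\lambda,k)-\operatorname{ind}(q;X_1)\le\operatorname{ind}(q+W^-;X_0)+r(k).
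$$

*Proof.* The space $X_0\oplus X_1$ lies in the form domain, so (3.3) gives

$$
N(\lambda,k)\ge\operatorname{ind}(q+W^+;X_0)+\operatorname{ind}(q+A\mu;X_1).
$$

Now take a subspace on which $q+V$ is negative definite. By (3.4), the map $u\mapsto(u_0,u_1)$ is injective on it, and the right side of (3.4) is negative definite on its image. Hence

$$
N(\lambda,k)\le\operatorname{ind}(q+W^-;X_0)+\operatorname{ind}(q-A\mu;X_1).
$$

It remains to apply Lemma 2.1 on $X_1$. ∎

### 3.1. Proof of the uniform bound (1.3)

Take $\Lambda=M$, $A=A_0$ and $W^\pm=\pm A_0\mu$. Inequality (3.3) is immediate. Inequality (3.4) follows from (3.1) and (3.2), since $\lambda\ge2b$.

The numbers $\operatorname{ind}(q+W^\pm;X_0)$ and $N_0(\lambda,k)-\operatorname{ind}(q;X_1)$ all lie between $0$ and $\dim X_0$. Lemma 3.1 therefore yields

$$
|N(\lambda,k)-N_0(\lambda,k)|\le\dim X_0+n\big(\tfrac1{2A_0};K(k)\big).
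$$

Averaging in $k$ and using (2.4) and (2.5), we obtain (1.3). ∎

### 3.2. Proof of the asymptotic formula (1.4)

Fix $\varepsilon\in(0,1)$. Let $F$ be the set given by Lemma 2.2 for $\mu$, and put $\mu'=1_F\mu$ and $\mu''=1_{F^c}\mu$. Define

$$
A=A_0+\frac4\varepsilon,\qquad W^+=V+\varepsilon\mu,\qquad W^-=V-\varepsilon\mu-(1+A_0)\mu''.
$$

Put $C_1=M+A_0+2$, so that $|\overline{W^\pm}-\overline V|\le(C_1-1)\varepsilon$. Fix also $\Lambda\ge|\overline V|+C_1$.

We first check the hypotheses of Lemma 3.1 for large $\lambda$. The elementary inequality

$$
\big||z+w|^2-|z|^2\big|\le\varepsilon|z|^2+\frac2\varepsilon|w|^2
$$

gives (3.3). It also gives

$$
(1_FV)[u]\ge(1_FV-\varepsilon\mu)[u_0]-\frac4\varepsilon\mu[u_1]-\frac4\varepsilon\mu'[u_2].
$$

On $F^c$ we drop $V_+$ and use (3.1):

$$
(1_{F^c}V)[u]\ge-A_0\mu''[u_0]-A_0\mu[u_1]-(1+\theta)V_-[u_2].
$$

Add these two inequalities and use $1_FV\ge V-\mu''$. We find that the left side of (3.4) exceeds the right side by at least

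$$
q[u_2]-(1+\theta)V_-[u_2]-\frac4\varepsilon\mu'[u_2].
$$

By (3.2) and by (2.3) with $\eta=\varepsilon\theta^2/8$, this is nonnegative for large $\lambda$, uniformly in $k$. Thus (3.4) holds.

Next, $B_{W^\pm}$ is the sum of an operator of norm at most $\varepsilon$ and an operator of rank $n(\varepsilon;B_{W^\pm})$. Hence

$$
\operatorname{ind}(q+W^+;X_0)\ge\operatorname{ind}(q+\overline V+C_1\varepsilon;X_0)-n(\varepsilon;B_{W^+}),
$$

$$
\operatorname{ind}(q+W^-;X_0)\le\operatorname{ind}(q+\overline V-C_1\varepsilon;X_0)+n(\varepsilon;B_{W^-}).
$$

Outside $\Sigma$ we have $||\xi|^2-\lambda|>\Lambda$. For every constant $\tau$ with $|\tau|\le\Lambda$, it follows that

$$
\operatorname{ind}(q+\tau;X_0)+\operatorname{ind}(q;X_1)=N_0(\lambda-\tau,k).
$$

Lemma 3.1 now gives

$$
N_0(\lambda-\overline V-C_1\varepsilon,k)-\tilde r(k)\le N(\lambda,k)\le N_0(\lambda-\overline V+C_1\varepsilon,k)+\tilde r(k),
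$$

where $\tilde r=n(\frac1{2A};K)+n(\varepsilon;B_{W^+})+n(\varepsilon;B_{W^-})$.

The function $N_0$ is monotone in the energy. By (2.2), (2.6) and Lemma 2.8, we therefore obtain

$$
\limsup_{\lambda\to\infty}\lambda^{1-d/2}\big\langle|N(\lambda,\cdot)-N_0(\lambda-\overline V,\cdot)|\big\rangle\le C\Big(C_1\varepsilon+\frac{A^2M^2}\Lambda\Big),
$$

with $C=C(\Gamma,a)$. Let first $\Lambda\to\infty$ and then $\varepsilon\to0$. ∎

## 4. Band overlap in two and three dimensions

### 4.1. Oscillation of the free counting function

The following lattice point estimate is known [2, 13]. We recall its short proof.

**Lemma 4.1.** *Let $d\in\{2,3\}$. For every $\lambda>0$, the function $N_0(\lambda,\cdot)$ is not almost everywhere constant. Moreover, there are $c_0,\lambda_1>0$, depending only on $\Gamma$, such that*

$$
\big\langle|N_0(\lambda,\cdot)-v(\lambda)|\big\rangle\ge4c_0\lambda^{\frac{d-1}4},\qquad\lambda\ge\lambda_1.
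$$

*Proof.* For $\gamma\in\Gamma\setminus\{0\}$,

$$
\big\langle e^{ik\cdot\gamma}(N_0(\lambda,k)-v(\lambda))\big\rangle=\frac1{|\Omega^*|}\int_{|\xi|<\rho}e^{i\gamma\cdot\xi}d\xi=\frac1{|\Omega^*|}\Big(\frac{2\pi\rho}{|\gamma|}\Big)^{d/2}J_{d/2}(\rho|\gamma|).
$$

The Bessel function satisfies $J_{d/2}(x)=\sqrt{2/(\pi x)}\,\big(\cos(x-\alpha)+O(1/x)\big)$ with $\alpha=(d+1)\pi/4$. For $d=2,3$, the periodic functions $\cos(x-\alpha)$ and $\cos(2x-\alpha)$ have no common zero. Therefore

$$
|J_{d/2}(x)|+|J_{d/2}(2x)|\ge cx^{-1/2}\qquad\text{for large }x.
$$

Apply this to the Fourier coefficients at $\gamma$ and $2\gamma$. Fixing $\rho$ and taking $|\gamma|$ large proves the first assertion. Fixing $\gamma$ and taking $\rho$ large proves the second. ∎

**Lemma 4.2.** *Let $d\in\{2,3\}$ and $\lambda'\ge\lambda_1$, and put $\ell=c_0(\lambda')^{(d-1)/4}$. If $\langle|N(\lambda,\cdot)-N_0(\lambda',\cdot)|\rangle\le\ell$, then*

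$$
\max_kN(\lambda,k)\ge v(\lambda')+\ell,\qquad\min_kN(\lambda,k)\le v(\lambda')-\ell.
$$

*Proof.* The function $N_0(\lambda',\cdot)-v(\lambda')$ has mean zero. By Lemma 4.1, its positive and negative parts each have mean at least $2\ell$. The positive and negative parts of $N(\lambda,\cdot)-v(\lambda')$ thus each have mean at least $\ell$. ∎

### 4.2. Proofs of Theorem 1.1, Theorem 1.2 and Proposition 1.1

*Proof of Theorem 1.1.* Put $\tau=0$ if $d=2$ and $\tau=\overline V$ if $d=3$. In both cases Theorem 1.3 gives

$$
\big\langle|N(\lambda,\cdot)-N_0(\lambda-\tau,\cdot)|\big\rangle=o\big(\lambda^{\frac{d-1}4}\big).
$$

Let $\lambda_\pm=\lambda\pm c\lambda^{(3-d)/4}$ with $0<c\le1$, and put

$$
j_1=\min_kN(\lambda_+,k),\qquad j_2=\max_kN(\lambda_-,k).
$$

For large $\lambda$, Lemma 4.2 and (2.2) yield

$$
j_2-j_1\ge c_0\lambda^{\frac{d-1}4}-\big(v(\lambda_+-\tau)-v(\lambda_--\tau)\big)\ge(c_0-C_\Gamma c)\lambda^{\frac{d-1}4},
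$$

where $C_\Gamma$ depends only on $\Gamma$. Choose $c$ so that $c_0-C_\Gamma c\ge c$.

For each $j$ with $j_1<j\le j_2$, the continuous function $E_j$ takes a value below $\lambda_-$ and a value at least $\lambda_+$. Its range therefore contains $[\lambda_-,\lambda_+]$. Finally, by (2.1) only finitely many bands meet a given bounded interval, so the number of gaps is finite. ∎

*Proof of Theorem 1.2.* We may assume $0<M\le\varepsilon_0\le1$. Put $\lambda_2=\max\{\lambda_1,2b,2\}$, and note that $M\log(\lambda/M)\le4M^{3/4}\lambda^{1/4}$. If $\varepsilon_0$ is small, (1.3) shows that Lemma 4.2 applies with $\lambda'=\lambda$ for every $\lambda\ge\lambda_2$. Then $N(\lambda,\cdot)$ is not constant, and so $[\lambda_2,\infty)\subset\sigma(H)$.

For lower energies we use the decomposition of $H^1_k$ associated with $\lambda_2$. The dimension of $X_0\oplus X_1$ is bounded, uniformly in $k$, by a number $L=L(\Gamma,a,b)$. On this space $\mu[w]\le LM\|w\|^2$, by the Cauchy–Schwarz inequality. Moreover, the left side of (3.2) remains nonnegative when $\lambda_2$ is replaced in $q$ by any $\lambda\le\lambda_2$.

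Put $\eta=A_0LM$. We test on $X_0\oplus X_1$ for a lower bound, and use the first inequality in (3.1) for an upper bound. This gives

$$
N_0(\lambda-\eta,k)\le N(\lambda,k)\le\min\{L,\,N_0(\lambda+\eta,k)\},\qquad\lambda\le\lambda_2.\tag{4.1}
$$

Let $E_j^0$ be the free Floquet eigenvalues, and put $\Delta_j=\max E_j^0-\min E_{j+1}^0$. We claim that $\Delta_j>0$. Otherwise, for $\lambda'=\max E_j^0>0$ we would have $N_0(\lambda',k)=j$ for almost every $k$, contrary to Lemma 4.1.

Suppose now that $\inf\sigma(H)<\lambda\le\lambda_2$ and $\lambda\notin\sigma(H)$. Then $N(\lambda,\cdot)$ equals a constant $j\in\{1,\dots,L\}$. By (4.1), $E_j^0<\lambda+\eta$ and $E_{j+1}^0\ge\lambda-\eta$ everywhere, so $\Delta_j\le2\eta$. This is impossible once $2A_0L\varepsilon_0<\min_{j\le L}\Delta_j$. ∎

*Proof of Proposition 1.1.* The set $\{V>s\}$ has measure at most $C/s$ in the unit cube, so $V$ is locally in weak $L^1$.

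Let $u\in H^1\cap L^2(V\,dx)$. On almost every line parallel to the $j$-th axis, $u$ is continuous and $|u|^2/|\sin\pi x_j|$ is integrable. Hence $u$ has zero trace on the hyperplanes $x_j\in\mathbb Z$. The operator is therefore a direct sum of copies of one operator on the unit cube, whose form domain is contained in $H_0^1((0,1)^d)$. That operator has compact resolvent, so $\sigma(H)$ is a discrete set unbounded above. ∎
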